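\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}
\newcommand{\op}[1]{\operatorname{#1}}
\allowdisplaybreaks[1]

\begin{document}

\title[An area-minimizing cone with a triple junction in $\mathbb{R}^7$]{A singular area-minimizing cone \\ with a triple junction in $\mathbb{R}^7$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a hypercone in $\mathbb{R}^7$ that minimizes area modulo $3$ and is a minimal set in the sense of Almgren. Away from its vertex it consists of three non-flat real-analytic minimal hypersurfaces meeting at equal angles along a common boundary. Thus, once triple junctions are allowed, curved singularities of area-minimizing hypersurfaces occur in a lower dimension than that of the Simons cone.

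As a consequence, the singular points of an $n$-dimensional area-minimizing hypersurface modulo $3$ which are not triple junctions can form a set of dimension $n-6$. We obtain similar cones modulo $p$ for every multiple $p$ of $3$ and for every sufficiently large $p$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the singularities of area-minimizing hypersurfaces whose sheets are allowed to meet along a common boundary. Without such junctions, every area-minimizing hypercone in $\mathbb{R}^7$ is a hyperplane by the theorem of Simons~\cite{Simons}, and the first singular cone occurs in $\mathbb{R}^8$~\cite{BDG}. Our main result shows that junctions lower this threshold:

\medskip
\noindent \textbf{Theorem A.} \textit{There is a $6$-dimensional cone $\mathbf{C} \subset \mathbb{R}^7$ such that $\mathbf{C} \setminus \{0\}$ is the union of three non-flat, real-analytic, minimal hypersurfaces-with-boundary meeting at $120^{\circ}$ along a cone over $S^1 \times S^1 \times S^2$, and such that:}
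\begin{enumerate}
\item[(i)] \textit{$\mathbf{C}$ is the interface of a perimeter-minimizing partition of $\mathbb{R}^7$ into three regions;}
\item[(ii)] \textit{suitably oriented, $\mathbf{C}$ is an area-minimizing cycle modulo $3$, and $\mathbf{C} \cap B_1(0)$ is the only minimizer with its boundary;}
\item[(iii)] \textit{$\mathbf{C}$ is a minimal set in the sense of Almgren.}
\end{enumerate}
\medskip

Taylor proved that an area-minimizing surface modulo $3$ in $\mathbb{R}^3$ has only triple junctions as interior singularities~\cite{Tay73}. Simon~\cite{Sim93} proved that an $n$-dimensional area-minimizing hypersurface modulo $3$ is, outside a closed set of dimension at most $n-3$, locally either smooth or a union of three $C^{1,\mu}$ sheets with a common boundary. The sheets and their common boundary are then real-analytic by the work of Kinderlehrer, Nirenberg, and Spruck~\cite{KNS}, which Krummel extended to any number of sheets~\cite{Krum14} and to any codimension~\cite{Krum16}. This leaves the question of how large the exceptional set really is.

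The known results for other classes suggest the answer $n-7$. That is the bound for hypersurfaces minimizing over the integers or modulo $2$~\cite{Fed70}. By White~\cite{Whi79}, a minimizing hypersurface modulo $4$ is smoothly immersed outside a set of dimension at most $n-7$. Wickramasekera~\cite{Wic} proved the same bound for the singular set of a stable codimension one integral varifold in which no sheets meet along a common boundary. For minimizers with junctions the bound is false:

\medskip
\noindent \textbf{Theorem B.} \textit{Let $n \geq 6$, and let $p$ be either a positive multiple of $3$ or a sufficiently large integer. There is an $n$-dimensional area-minimizing cycle modulo $p$ in $\mathbb{R}^{n+1}$ whose tangent cone at each point of an $(n-6)$-dimensional plane is not polyhedral. Near every other point, its support is a real-analytic hypersurface or a union of three real-analytic hypersurfaces with a common boundary.}
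\medskip

Theorem A also bears on the classification of soap film singularities; see~\cite{SM} for this circle of problems. In $\mathbb{R}^3$ the minimal cones are the three polyhedral cones of Plateau's laws~\cite{Tay76}. In higher dimensions, the cones over the codimension two skeleta of the regular simplex~\cite{LM} and of the cube~\cite{Bra} are minimizing, and the regularity theory near the top strata was developed by Colombo, Edelen, and Spolaor~\cite{CES}. Minimizing clusters asymptotic to curved cones have been constructed in ambient dimension at least $8$; see~\cite{NNS}. To our knowledge, $\mathbf{C}$ is the first non-polyhedral Almgren minimal hypercone in ambient dimension less than $8$. We do not determine whether such cones exist in $\mathbb{R}^4$, $\mathbb{R}^5$, or $\mathbb{R}^6$.

The cone $\mathbf{C}$ is invariant under $O(2) \times O(2) \times O(3)$. As in the equivariant constructions of Lawson~\cite{Law}, it is found by solving an ordinary differential equation. To prove that it is minimizing we use the paired calibrations of Lawlor and Morgan~\cite{LM} and Brakke~\cite{Bra}. We relax the condition of zero divergence to a sign condition, as De Philippis and Paolini~\cite{DP} do for the Simons cone. Our vector fields lose length away from the cone and carry the excess flux off radially, an idea from~\cite{Bra} and from Lawlor~\cite{Lawlor}.

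There are two main difficulties. Two of the three sheets are not explicit, and the calibration inequalities must be equalities along the cone. We build the vector fields out of the exact solution in such a way that the vanishing factors divide out algebraically. What remains are polynomial inequalities of low degree, for which rough bounds on the solution suffice. No computer is needed to check them.

\medskip
\noindent \textbf{Organization of paper.} Section \ref{sec:prelim} fixes notation and proves the calibration criterion. In Section \ref{sec:results} we state the precise result, Theorem \ref{mainthm}, and deduce Theorems A and B. The cone is constructed in Section \ref{sec:cone}. In Section \ref{sec:calib} we construct the vector fields and prove Theorem \ref{mainthm}.

\section{Preliminaries} \label{sec:prelim}

\subsection{Notation} We write points of $\mathbb{R}^7 = \mathbb{R}^2 \times \mathbb{R}^2 \times \mathbb{R}^3$ as $P = (P_1,P_2,P_3)$ and set
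\begin{equation*}
x = |P_1|, \qquad y = |P_2|, \qquad z = |P_3|.
\end{equation*}
Where $xyz \neq 0$, the gradients $e_x,e_y,e_z$ of $x,y,z$ are orthonormal. We abbreviate $V_x e_x + V_y e_y + V_z e_z$ to $(V_x,V_y,V_z)$, so the position vector is $P = (x,y,z)$. If the components of $V$ depend only on $x,y,z$, then
\begin{equation} \label{div}
\op{div} V = \partial_x V_x + \frac{V_x}{x} + \partial_y V_y + \frac{V_y}{y} + \partial_z V_z + \frac{2V_z}{z}.
\end{equation}
If $\psi$ is homogeneous of degree $-1$, then
\begin{equation} \label{radial}
\op{div}(\psi P) = 6\psi.
\end{equation}
We let $\mathcal{H}^k$ denote $k$-dimensional Hausdorff measure. All decimals below stand for exact rational numbers.

\subsection{Partitions} Let $I$ be a finite set with weights $\sigma_{ij} = \sigma_{ji} > 0$ for $i \neq j$. A \textit{partition} of $\mathbb{R}^{n+1}$ is a family $E = \{E_i\}_{i \in I}$ of sets of locally finite perimeter, possibly empty, which are disjoint and cover $\mathbb{R}^{n+1}$ up to null sets. We let $M_{ij} = \partial^* E_i \cap \partial^* E_j$, and we let $\nu_{ij}$ be the unit normal of $M_{ij}$ pointing into $E_i$. For an open ball $B$ we set
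\begin{equation*}
\mathcal{P}(E;B) = \sum_{i<j} \sigma_{ij} \, \mathcal{H}^n(M_{ij} \cap B).
\end{equation*}

\begin{definition}
A partition $E$ is uniquely minimizing if the following holds for every ball $B$. Whenever a partition $E'$ agrees with $E$ outside a compact subset of $B$, we have $\mathcal{P}(E';B) \geq \mathcal{P}(E;B)$, with equality only if $E' = E$ up to null sets.
\end{definition}

\subsection{Flat chains modulo $p$ and minimal sets} \label{sec:modp} We refer to~\cite[4.2.26]{Fed} and~\cite{Whi96} for the following facts. A locally flat $(n+1)$-chain modulo $p$ in $\mathbb{R}^{n+1}$ is a measurable function with values in $\mathbb{Z}_p$. Its boundary has locally finite mass exactly when its level sets form a partition $E$. In that case the mass of the boundary in $B$ is $\mathcal{P}(E;B)$, where $\sigma_{ij}$ is the distance from $i-j$ to $p\mathbb{Z}$. By the cone construction, every compactly supported $n$-cycle modulo $p$ bounds a compactly supported $(n+1)$-chain.

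Suppose that $\{E_i\}_{i \in \mathbb{Z}_p}$ is uniquely minimizing for these weights, and let $T = \partial \sum_i i \, [E_i]$. By the facts above, every compactly supported modification of $T$ of locally finite mass comes from a compactly supported modification of $E$. Hence $T$ is area-minimizing modulo $p$, and its restriction to any ball is the only minimizer with its boundary.

A closed set $K$ of locally finite $\mathcal{H}^n$-measure is \textit{minimal in the sense of Almgren}~\cite{Alm} if $\mathcal{H}^n(K \cap U) \leq \mathcal{H}^n(\Phi(K \cap U))$ for every Lipschitz map $\Phi : \mathbb{R}^{n+1} \to \mathbb{R}^{n+1}$ for which $U = \{P : \Phi(P) \neq P\}$ is bounded.

\subsection{Paired subcalibrations} The next lemma combines the criteria of~\cite{LM} and~\cite{DP}.

\begin{lemma} \label{calib_lemma}
Let $E$ be a partition of $\mathbb{R}^{n+1}$. Let $X_i$, $i \in I$, be bounded vector fields whose distributional divergences are locally integrable functions. Suppose that for all $i \neq j$:
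\begin{enumerate}
\item[(i)] $|X_i - X_j| \leq \sigma_{ij}$ almost everywhere;
\item[(ii)] $X_i - X_j$ extends continuously to $\mathcal{H}^n$-a.e.~point of $M_{ij}$, with value $\sigma_{ij} \nu_{ij}$;
\item[(iii)] $\op{div} X_i > \op{div} X_j$ almost everywhere in $E_i$.
\end{enumerate}
Then $E$ is uniquely minimizing. So is the partition $\{E_i \times \mathbb{R}^l\}$ of $\mathbb{R}^{n+1+l}$ for each $l \geq 1$.
\end{lemma}

\begin{proof}
Let $E'$ agree with $E$ outside a compact subset of $B$. Let $X_i^r$ be the mollification of $X_i$ at scale $r$, and let
\begin{equation*}
\mathcal{F}_r(E') = \sum_i \int_B X_i^r \cdot D\mathbf{1}_{E_i'} = \sum_{i<j} \int_{M_{ij}' \cap B} (X_i^r - X_j^r) \cdot \nu_{ij}' \, d\mathcal{H}^n.
\end{equation*}
By (i), $\mathcal{F}_r(E') \leq \mathcal{P}(E';B)$. By (ii), $\mathcal{F}_r(E) \to \mathcal{P}(E;B)$ as $r \downarrow 0$. Integration by parts gives
\begin{equation*}
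\mathcal{F}_r(E') - \mathcal{F}_r(E) = \sum_i \int (\mathbf{1}_{E_i} - \mathbf{1}_{E_i'}) \op{div} X_i^r.
\end{equation*}
Letting $r \downarrow 0$,
\begin{equation*}
\mathcal{P}(E';B) - \mathcal{P}(E;B) \geq \sum_{i \neq j} \int_{E_i \cap E_j'} (\op{div} X_i - \op{div} X_j).
\end{equation*}
By (iii) the right-hand side is positive unless $E' = E$. For the last assertion, extend each $X_i$ to be independent of the new variables.
\end{proof}

\section{Statement of main results and applications} \label{sec:results}

\subsection{Main result} We allow the weight of one interface to differ slightly from $1$. This is needed only for moduli not divisible by $3$, and the reader interested in Theorem A may take $\sigma = 1$ throughout.

\begin{theorem} \label{mainthm}
There is $\varepsilon > 0$ with the following property. If $|\sigma - 1| < \varepsilon$, then there is a positive, even, real-analytic function $g$ on a neighborhood of $[-1,1]$ such that the partition of $\mathbb{R}^7$ given by
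\begin{equation} \label{cells}
\begin{gathered}
E_1 = \{ y < x, \ z < x \, g(y/x) \}, \qquad E_2 = \{ x < y, \ z < y \, g(x/y) \}, \\
E_3 = \mathbb{R}^7 \setminus \overline{E_1 \cup E_2},
\end{gathered}
\end{equation}
with weights $\sigma_{12} = \sigma$ and $\sigma_{13} = \sigma_{23} = 1$, admits vector fields $X_1,X_2,X_3$ as in Lemma \ref{calib_lemma}. In particular, it is uniquely minimizing. Its three interfaces are minimal, and along their common boundary
\begin{equation} \label{balance}
\nu_{13} - \nu_{23} = \sigma \, \nu_{12}.
\end{equation}
\end{theorem}

\begin{remark} {\rm
The interface $M_{12}$ is the part $\{x = y, \ z < g(1) \, x\}$ of the product of $\mathbb{R}^3$ with the cone over the Clifford torus. The whole product is unstable, because its curvature blows up along $\{x = y = 0\}$. In \eqref{cells} the region $E_3$ occupies a conical neighborhood of that subspace.
} \end{remark}

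\subsection{Application to flat chains and soap films}

\begin{proof}[Proof of Theorem A]
Take $\sigma = 1$ and let $\mathbf{C} = \partial E_1 \cup \partial E_2$. The common boundary of the three interfaces is $\{x = y, \ z = g(1) \, x\}$, which is a cone over $S^1 \times S^1 \times S^2$. Since $g$ is even and real-analytic, away from the origin the closures of the interfaces are real-analytic hypersurfaces-with-boundary. By \eqref{balance} they meet at $120^{\circ}$. Each is connected and invariant under $O(2) \times O(2) \times O(3)$. This group preserves no hyperplane, so by analyticity none of them contains a flat open set.

Statement (i) is part of Theorem \ref{mainthm}. Statement (ii) follows by Subsection \ref{sec:modp}, since all the weights for $\mathbb{Z}_3$ equal $1$. Let $T$ be the resulting cycle.

For (iii), let $\Phi$ and $U$ be as in Subsection \ref{sec:modp}, and let $T_B$ be the restriction of $T$ to a ball $B \supset \overline{U}$. The chain $\Phi_{\#} T_B$ has the same boundary as $T_B$, and its multiplicity modulo $3$ is at most one. Hence by (ii),
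\begin{equation*}
\mathcal{H}^6(\mathbf{C} \cap B) \leq \mathcal{H}^6(\Phi(\mathbf{C} \cap B)) \leq \mathcal{H}^6(\Phi(\mathbf{C} \cap U)) + \mathcal{H}^6(\mathbf{C} \cap B \setminus U). \qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $k$ be the integer nearest to $p/3$, and let $\sigma = (p-2k)/k$. Then $\sigma = 1$ if $3$ divides $p$, and $\sigma \to 1$ as $p \to \infty$, so Theorem \ref{mainthm} applies. Give $E_3,E_1,E_2$ the labels $0,k,p-k \in \mathbb{Z}_p$ respectively, and let the regions with the other labels be empty. Define $Z_j$ for $0 \leq j \leq p$ by interpolating linearly in $j$ between
\begin{equation*}
Z_0 = kX_3, \qquad Z_k = kX_1, \qquad Z_{p-k} = kX_2, \qquad Z_p = kX_3.
\end{equation*}
Then $|Z_{j+1} - Z_j| \leq 1$, so Lemma \ref{calib_lemma}(i) holds for the weights of $\mathbb{Z}_p$. Conditions (ii) and (iii) are inherited from the $X_i$. Thus the boundary of the corresponding $\mathbb{Z}_p$-valued function on $\mathbb{R}^7 \times \mathbb{R}^{n-6}$ is area-minimizing modulo $p$. This cycle is its own tangent cone at each point of $\{0\} \times \mathbb{R}^{n-6}$. As in the proof of Theorem A, its sheets are not flat, and it has the stated structure elsewhere.
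\end{proof}

\section{Construction of the cone} \label{sec:cone}

\subsection{Setup} In the region $y \leq x$ we set
\begin{equation*}
t = y/x, \qquad v = 1 - t^2, \qquad u = x \, g(t).
\end{equation*}
Thus $u_x = g - tg'$ and $u_y = g'$. We will use the following functions of $t$:
\begin{equation} \label{notation}
\begin{gathered}
\chi = \frac{g'}{t}, \qquad \eta = \frac{tg'}{g}, \qquad \rho = \frac{1+t^2}{g^2}, \qquad m = |\nabla u|^2, \\
W = \sqrt{1+m}, \qquad \omega = \frac{\sigma W}{\sqrt{2}}, \qquad \zeta = u_x - \omega.
\end{gathered}
\end{equation}
The normals of the partition \eqref{cells} are $\nu_{12} = (1,-1,0)/\sqrt{2}$ and $\nu_{13} = (u_x,u_y,-1)/W$. The normal $\nu_{23}$ is obtained from $\nu_{13}$ by interchanging the roles of $x$ and $y$.

By \eqref{div}, $M_{12}$ is minimal, and $M_{13}$ and $M_{23}$ are minimal if and only if
\begin{equation} \label{mse}
\op{div} \left( \frac{\nabla u}{W} \right) = \frac{2}{uW}.
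\end{equation}
The Hessian of $u$ in $(x,y)$ is $x^{-1} g'' \, (t,-1) \otimes (t,-1)$, and
\begin{equation*}
(1+t^2) W^2 - (tu_x - u_y)^2 = 1 + t^2 + g^2 = W^2 + t^2 \big( 1 + 2g\chi - (1+t^2)\chi^2 \big).
\end{equation*}
Hence \eqref{mse} is equivalent to
\begin{equation} \label{ode}
(1 + \lambda t^2) \, g'' + v\chi = \frac{2}{g} - g, \quad \text{where} \quad \lambda = \frac{1 + 2g\chi - (1+t^2)\chi^2}{W^2}.
\end{equation}
The balancing condition \eqref{balance} is equivalent to
\begin{equation} \label{bc}
u_x - u_y = \omega \quad \text{at } t = 1.
\end{equation}

\subsection{The initial value problem}

\begin{lemma} \label{ivp_lemma}
Let $1.285 \leq a \leq 1.3$ and $c = 1/a - a/2$. Equation \eqref{ode} has an even real-analytic solution on a neighborhood of $[-1,1]$ with $g(0) = a$, depending continuously on $a$ in $C^1([0,1])$. On $[0,1]$ it satisfies
\begin{equation} \label{ivp_bounds}
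c \, (1 - t^2/6) \leq \chi \leq c \, (1 - 0.09 \, t^2), \qquad \chi' \leq 0, \qquad 0.068 \leq g'' \leq \chi.
\end{equation}
\end{lemma}

\begin{proof}
Note that $0.119 \leq c \leq 0.136$. We can write \eqref{ode} as
\begin{equation*}
(t^2 \chi)' = t \, F(t^2,g,\chi), \qquad F = \frac{2/g - g + (1+\lambda) \, t^2 \chi}{1 + \lambda t^2}.
\end{equation*}
So we look for a solution of
\begin{equation*}
\chi(t) = \int_0^1 r \, F(r^2t^2,g(rt),\chi(rt)) \, dr, \qquad g(t) = a + t^2 \int_0^1 r \, \chi(rt) \, dr.
\end{equation*}
Since $\partial F/\partial \chi = O(t^2)$, the right-hand side is a contraction on even holomorphic functions $\chi$ near the constant $c$ on a small disk about $0$. This gives a local solution with $\chi(0) = c$, depending continuously on $a$. It remains to prove \eqref{ivp_bounds} for as long as the solution exists in $[0,1]$, since these bounds allow it to be continued past $t = 1$.

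Define real-analytic functions $\kappa$ and $\vartheta$ by
\begin{equation*}
\chi = c \, (1 - \kappa t^2), \qquad \frac{2}{g} - g = c \, (2 - \vartheta t^2), \quad \text{so that} \quad \vartheta = \left( 1 + \frac{2}{ag} \right) \frac{g-a}{ct^2}.
\end{equation*}
Then \eqref{ode} reads
\begin{equation} \label{ode2}
(1 + \lambda t^2) \, g'' = c \, \big( 1 + (1-\vartheta) t^2 + \kappa t^2 v \big).
\end{equation}
Since $g'' = c \, (1 - 3\kappa t^2 - \kappa' t^3)$, this is the same as
\begin{equation} \label{kappa_ode}
(1 + \lambda t^2) \, t\kappa' = \lambda + \vartheta - 1 - \kappa \, \big( 4 + (3\lambda - 1) t^2 \big).
\end{equation}

Suppose that $0.09 \leq \kappa \leq 1/6$ on $[0,t_0]$, where $t_0 \leq 1$. On this interval,
\begin{gather*}
0.099 \leq \chi \leq 0.136, \qquad \frac{11}{24} \leq \frac{g-a}{ct^2} \leq \frac{1}{2}, \\
1.285 \leq g \leq 1.368, \qquad 1.211 \leq u_x \leq a.
\end{gather*}
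It follows that $2.466 \leq W^2 \leq 2.71$, that the numerator of $\lambda$ lies in $[1.23, 1.354]$, and that $2.12 \leq 1 + 2/(ag) \leq 2.22$. Therefore
\begin{equation} \label{lambda_bounds}
0.45 \leq \lambda \leq 0.55, \qquad 0.97 \leq \vartheta \leq 1.11.
\end{equation}
At $t = 0$ these bounds hold with no assumption on $\kappa$, so \eqref{kappa_ode} gives $0.105 \leq \kappa(0) \leq 0.165$.

If $\kappa(t_0) = 1/6$, then the right-hand side of \eqref{kappa_ode} at $t_0$ is at most $0.66 - 2/3 < 0$. If $\kappa(t_0) = 0.09$, then it is at least $0.73 \, \lambda + \vartheta - 1.27 > 0$. So $\kappa$ cannot reach either value for a first time. This proves the bounds on $\chi$ and shows that \eqref{lambda_bounds} holds on $[0,1]$.

Next, $\chi' = -ct \, (2\kappa + t\kappa')$, and by \eqref{kappa_ode},
\begin{equation*}
(1 + \lambda t^2)(2\kappa + t\kappa') = \lambda + \vartheta - 1 - \kappa \, \big( 2 - (1-\lambda) t^2 \big) \geq 0.42 - \tfrac{1}{3} > 0.
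\end{equation*}
Hence $\chi' \leq 0$ and $g'' = \chi + t\chi' \leq \chi$. Finally, \eqref{ode2} gives $g'' \geq 0.89 \, c/1.55 \geq 0.068$.
\end{proof}

\subsection{The boundary condition} The following lemma contains all the information about $g$ that is used in Section \ref{sec:calib}.

\begin{lemma} \label{profile_lemma}
If $\varepsilon$ is sufficiently small and $|\sigma - 1| < \varepsilon$, then one of the solutions in Lemma \ref{ivp_lemma} satisfies \eqref{bc}. For this solution and $0 < t \leq 1$:
\begin{enumerate}
\item[(a)] $1.285 \leq g \leq 1.357$, \ $g^2 \leq 1.842$, \ and $\rho \leq 1.11 - 0.48 \, v$;
\item[(b)] $1.54 \leq m \leq \min\{1.69, \, 1.3 \, g\}$;
\item[(c)] $0 < \eta \leq \min\{t^2/9, \, 1/12 - v/18\}$ \ and $\eta + tW'/W \geq 0$;
\item[(d)] $\omega \geq 1.126$ \ and $\omega g^2 \leq 2.1$;
\item[(e)] $\zeta \geq \max\{g', \, 0.104\}$ \ and $\zeta - tg' \geq 0.104 \, v$.
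\end{enumerate}
\end{lemma}

\begin{proof}
Integrating \eqref{ivp_bounds},
\begin{equation} \label{g_bounds}
g(t) \geq a + \tfrac{11}{24} \, ct^2, \qquad g(1) \leq a + 0.4775 \, c, \qquad \tfrac{5}{6} \, c \leq g'(1) \leq 0.91 \, c.
\end{equation}
Since $u_x > u_y$, condition \eqref{bc} says that $\Psi = (\sigma^2 - 1) W(1)^2$, where
\begin{equation*}
\Psi = \big( 2(u_x - u_y)^2 - W^2 \big) \big|_{t=1} = g(1)^2 - 6 \, g(1) \, g'(1) + 6 \, g'(1)^2 - 1.
\end{equation*}
In the range considered, the last expression is increasing in $g(1)$ and decreasing in $g'(1)$. If $a = 1.285$, then $g(1) \leq 1.35$ and $g'(1) \geq 0.113$, so $\Psi < -0.01$. If $a = 1.3$, then $g(1) \geq 1.354$ and $g'(1) \leq 0.109$, so $\Psi > 0.01$. For small $\varepsilon$, the intermediate value theorem provides a value of $a$ for which \eqref{bc} holds. We fix this value.

The function $a \mapsto a + \beta \, (1/a - a/2)$ is increasing on $[1.285,1.3]$ when $0 \leq \beta \leq 1/2$. So by \eqref{g_bounds},
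\begin{equation*}
1.285 + 0.062 \, t^2 \leq g \leq 1.357, \qquad 1.8144 \leq g(1)^2 \leq 1.8415.
\end{equation*}
In particular $g^2 \geq 1.81 - 0.16 \, v$. Now (a) follows from
\begin{equation*}
(1.11 - 0.48 \, v)(1.81 - 0.16 \, v) - (2 - v) = 0.0091 - 0.0464 \, v + 0.0768 \, v^2 > 0.
\end{equation*}

Since $\Psi = O(\varepsilon)$, at $t = 1$ we have
\begin{equation*}
1 - 6\eta + 6\eta^2 = g^{-2} + O(\varepsilon), \qquad W^2 = \frac{2g^2 + 4}{3} + O(\varepsilon).
\end{equation*}
Here $0.543 \leq g(1)^{-2} \leq 0.552$. The decreasing function $1 - 6\eta + 6\eta^2$ exceeds $0.553$ at $\eta = 0.081$ and equals $13/24 < 0.542$ at $\eta = 1/12$. Thus for small $\varepsilon$,
\begin{equation} \label{endpoint}
0.081 \leq \eta(1) \leq \tfrac{1}{12}, \qquad 2.542 \leq W(1)^2 \leq 2.562, \qquad 1.126 \leq \omega(1) \leq 1.133.
\end{equation}
As $\chi$ is nonincreasing, it follows that $\chi \geq g'(1) \geq 0.081 \cdot 1.347 \geq 0.109$ on $[0,1]$.

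We have $u_x' = -tg''$ and $u_y' = g''$, so
\begin{equation*}
W' = -\frac{tg'' \, (u_x - \chi)}{W} \leq 0.
\end{equation*}
Together with $m(0) = a^2$, $a \leq g$, and \eqref{endpoint}, this gives (b) and $\omega \geq 1.126$. Since $g'' \leq \chi$ and $u_x/W^2 \leq 1/2 \leq 1/g$, it also gives $W'/W \geq -g'/g$. This is the second part of (c). It shows that $\omega g^2$ is nondecreasing, so $\omega g^2 \leq 1.133 \cdot 1.842 \leq 2.1$, which completes (d).

For the first part of (c), we have $\eta = t^2 \chi/g \leq t^2/9$ and
\begin{equation*}
\eta' = \frac{t}{g} \left( \chi + g'' - \frac{t^2 \chi^2}{g} \right) \geq \frac{0.109 + 0.068 - 0.015}{1.357} \, t \geq \frac{t}{9}.
\end{equation*}
Integrating over $[t,1]$ gives $\eta \leq 1/12 - v/18$.

Finally, $\zeta(1) = g'(1)$ by \eqref{bc}. Since $u_x - \chi \leq 1.191$ and $\sqrt{2} \, W \geq 2.254$, for small $\varepsilon$ we have
\begin{equation*}
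-\zeta' = tg'' \left( 1 - \frac{\sigma (u_x - \chi)}{\sqrt{2} \, W} \right) \geq 0.47 \, tg''.
\end{equation*}
Hence $\zeta \geq g'(1) \geq \max\{g', 0.109\}$. Also $(tg' - \zeta)' \geq t \, (\chi + 1.47 \, g'') \geq 0.208 \, t$, and integrating over $[t,1]$ completes (e).
\end{proof}

\section{Minimality of the cone} \label{sec:calib}

\subsection{Setup} Let $g$ be as in Lemma \ref{profile_lemma}. We work in the half $\{y < x\}$ of $\mathbb{R}^7$ and then reflect. Up to a null set, this half is the union of
\begin{equation*}
\Omega_- = \{0 < y < x, \ 0 < z < u\} \subset E_1, \qquad \Omega_+ = \{0 < y < x, \ z > u\} \subset E_3.
\end{equation*}
We will construct vector fields $A$ and $D$ on $\Omega_- \cup \Omega_+$ and take
\begin{equation} \label{X_defn}
X_1 = \frac{A}{W}, \qquad X_2 = \frac{A}{W} - \frac{\sigma D}{\sqrt{2}}, \qquad X_3 = 0.
\end{equation}
Observe that
\begin{equation*}
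|X_1|^2 - |X_2|^2 = \frac{\sqrt{2} \, \sigma}{W} \left( A \cdot D - \frac{\omega}{2} \, |D|^2 \right).
\end{equation*}
So condition (i) of Lemma \ref{calib_lemma} will follow from
\begin{equation} \label{goals}
|A| \leq W, \qquad |D|^2 \leq 2, \qquad A \cdot D \geq \frac{\omega}{2} \, |D|^2.
\end{equation}

Let $s = z/u$ in $\Omega_-$ and $s = u/z$ in $\Omega_+$. In both regions set
\begin{equation*}
w = 1 - s^2, \qquad Q = 1 + w/2.
\end{equation*}
Then $t,s,v,w$ all lie in $(0,1)$, and
\begin{equation} \label{Q_identities}
\frac{d(sQ)}{ds} = \frac{3w}{2}, \qquad s^2 Q = 1 - \frac{w(1+w)}{2}, \qquad s^2 Q^2 = 1 - \frac{w^2(3+w)}{4}.
\end{equation}

We need a vector field which moves flux along $M_{13}$ toward the junction. Let
\begin{equation*}
Y = v \, \big( -\eta x, \, (1-\eta) y, \, 0 \big).
\end{equation*}
Since $yu_y = \eta u$ and $xu_x = (1-\eta) u$, we have $Y \cdot \nabla u = 0$. Thus every function of $u$ and $z$ is constant along $Y$. By \eqref{div}, $\op{div} Y = 4v - 2 - 4v\eta$, and $Y \cdot \nabla t = vt$. Hence by Lemma \ref{profile_lemma}(c),
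\begin{equation} \label{divY}
W \op{div}(Y/W) = 4v - 2 - v \, (4\eta + tW'/W) < 4v - 2.
\end{equation}

Let $\mu = 1$ in $\Omega_-$ and $\mu = m$ in $\Omega_+$, and set
\begin{equation*}
b = \frac{3}{20} + \frac{\mu}{4} + \frac{v}{30}, \qquad \delta = \frac{v\eta}{20}, \qquad
H = b \, (1,t,0) - \frac{Y}{20x}.
\end{equation*}
In components, $H = (b + \delta, \, t(b + \delta - v/20), \, 0)$. Since $\eta \leq t^2/9$, we have $(1,t,0) \cdot Y/x \geq \frac{7}{9} vt^2$ and $|Y/x|^2 \leq vt^2$. As $b \geq 2/5$, it follows that
\begin{equation} \label{H_facts}
H \cdot \nabla u = bg, \qquad |H|^2 \leq b^2 (1+t^2) = b^2 \rho g^2, \qquad 0 \leq H_y \leq H_x.
\end{equation}

\subsection{The vector field $A$} In $\Omega_-$ we define
\begin{equation} \label{A_minus}
A = \nabla u - sQ \, e_z + \frac{w}{u} \left( bP - \frac{Y}{20} \right) = \nabla u + \frac{w}{g} \, H - s \, (Q - bw) \, e_z.
\end{equation}
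In $\Omega_+$ we define
\begin{equation} \label{A_plus}
A = sQ \, \nabla u - e_z - \frac{w}{z} \left( bP - \frac{Y}{20} \right) = s \left( Q \, \nabla u - \frac{w}{g} \, H \right) - (1 + bw) \, e_z.
\end{equation}

\begin{lemma} \label{A_lemma}
We have $\op{div}(A/W) > 0$ in $\Omega_-$ and $\op{div}(A/W) < 0$ in $\Omega_+$. In both regions $|A| \leq W$.
\end{lemma}

\begin{proof}
By \eqref{div}, \eqref{radial}, \eqref{mse}, and \eqref{Q_identities},
\begin{align*}
\op{div}(A/W) &= \frac{w}{uW} \left( 6b - 1 - \frac{3}{2} - \frac{W \op{div}(Y/W)}{20} \right) && \text{in } \Omega_-, \\
\op{div}(A/W) &= -\frac{w}{zW} \left( 6b - 1 - \frac{3m}{2} - \frac{W \op{div}(Y/W)}{20} \right) && \text{in } \Omega_+.
\end{align*}
Since $6b = 1 + 3\mu/2 + (4v-2)/20$, both brackets are positive by \eqref{divY}.

For the bound on $|A|$, we first show that
\begin{equation} \label{b_ineq}
b + (1 + \rho) \, b^2 \leq 3\mu/4.
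\end{equation}
By Lemma \ref{profile_lemma}(a), we may replace $1 + \rho$ by $2.11 - 0.48 \, v$. The difference of the two sides is convex in $\mu$, so it suffices to check $\mu = 1$ and $\mu = 1.69$. Write $b = b_0 + v/30$. Dropping a negative cubic term, the left-hand side is at most
\begin{equation*}
b_0 + 2.11 \, b_0^2 + \left( \frac{1 + 4.22 \, b_0}{30} - 0.48 \, b_0^2 \right) v + \left( \frac{2.11}{900} - 0.032 \, b_0 \right) v^2.
\end{equation*}
If $\mu = 1$, then $b_0 = 0.4$ and this is at most $0.7376 + 0.0128 \, v - 0.01 \, v^2 < 0.75$. If $\mu = 1.69$, then $b_0 = 0.5725$, the coefficients of $v$ and $v^2$ are negative, and the constant term is less than $1.265 < 3\mu/4$. This proves \eqref{b_ineq}.

By \eqref{Q_identities} and \eqref{H_facts},
\begin{align*}
|A|^2 - W^2 &\leq w^2 \left( b \, (1+w) + b^2 (1 + \rho - w) - \frac{3+w}{4} \right) && \text{in } \Omega_-, \\
|A|^2 - W^2 &\leq w^2 \left( b \, (1+w) + b^2 (1 + \rho - \rho w) - \frac{m(3+w)}{4} \right) && \text{in } \Omega_+.
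\end{align*}
For fixed $t$ both brackets are affine in $w$, and by \eqref{b_ineq} they are nonpositive at $w = 0$. The first has slope $-(b - 1/2)^2 \leq 0$. At $w = 1$ the second equals
\begin{equation*}
(1+b)^2 - 1 - m \leq (1.184 + m/4)^2 - 1 - m.
\end{equation*}
This convex function of $m$ is negative at $m = 1.54$ and at $m = 1.69$, so Lemma \ref{profile_lemma}(b) finishes the proof.
\end{proof}

\subsection{The vector field $D$ in $\Omega_-$} In this subsection let
\begin{equation*}
d = 0.4085 - 0.05 \, s^2, \qquad f = 0.15 - 0.06 \, s^2, \qquad k = d - f = 0.2585 + 0.01 \, s^2.
\end{equation*}
We define
\begin{equation} \label{D_minus}
\begin{aligned}
D &= \big( 1, \, -t(1 + v/2), \, 0 \big) + \frac{vd}{x} \, P - \frac{vzf}{x} \, e_z \\
&= \big( 1 + vd, \ -t(1 + v/2 - vd), \ gsvk \big).
\end{aligned}
\end{equation}

\begin{lemma} \label{D_minus_lemma}
In $\Omega_-$ we have $\op{div} D > 0$, $|D|^2 \leq 2$, and $A \cdot D \geq \frac{\omega}{2} |D|^2$.
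\end{lemma}

\begin{proof}
The identities \eqref{Q_identities} also hold with $t$, $v$, $1 + v/2$ in place of $s$, $w$, $Q$. With \eqref{div} and \eqref{radial} they give
\begin{equation*}
x \op{div} D = -2v + 6vd - v \, (0.45 - 0.3 \, s^2) = 0.001 \, v > 0
\end{equation*}
and
\begin{equation*}
|D|^2 - 2 = v^2 \left( d + 2d^2 + g^2 s^2 k^2 - \tfrac{3}{4} - v \, (d - \tfrac{1}{2})^2 \right).
\end{equation*}
The function $d + 2d^2 + 1.842 \, s^2 k^2$ is convex in $s^2$. It is less than $0.743$ at $s = 0$ and less than $0.749$ at $s = 1$. Hence $|D|^2 \leq 2$.

We now take the inner product of $D$ with the three terms on the right of \eqref{A_minus}. Since $t(1 + v/2) \leq 1$ and $u_x + tu_y = g$, we have $\nabla u \cdot D \geq u_x - u_y + gvd$. Since $D_x \geq 1$ and $D_y \geq -1$, \eqref{H_facts} gives $H \cdot D \geq 0$. Since $s^2 Q \leq 1$ and $0 \leq k \leq d$, we have $A_z D_z \geq -gvd$. By Lemma \ref{profile_lemma}(e), we conclude that
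\begin{equation*}
A \cdot D \geq u_x - u_y = \omega + \zeta - g' \geq \omega \geq \frac{\omega}{2} \, |D|^2. \qedhere
\end{equation*}
\end{proof}

\subsection{The vector field $D$ in $\Omega_+$} In this subsection let
\begin{gather*}
\varphi = 1 - 0.75 \, w, \qquad d = 0.351 - 0.09 \, w - 0.1 \, w^2, \qquad f = 0.09 \, (1-w) + 0.3 \, w^2, \\
h = \varphi/2 - d = 0.149 - 0.285 \, w + 0.1 \, w^2, \qquad k = d - f = 0.261 - 0.4 \, w^2.
\end{gather*}
We define
\begin{equation} \label{D_plus}
\begin{aligned}
D &= s \, \big( Q, \, -t(Q + v\varphi/2), \, 0 \big) + \frac{gvd}{z} \, P - gvf \, e_z \\
&= \big( sD_1, \ -stD_2, \ gvk \big),
\end{aligned}
\end{equation}
where $D_1 = Q + vd$ and $D_2 = Q + vh$. We record that
\begin{equation} \label{easy}
|h| \leq 0.149 < d \leq 0.351, \qquad |k| \leq 0.261, \qquad 0 < D_2 \leq 1.5.
\end{equation}

\begin{lemma} \label{D_plus_lemma}
In $\Omega_+$ we have $\op{div} D > 0$, $|D|^2 \leq 2$, and $A \cdot D \geq \frac{\omega}{2} |D|^2$.
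\end{lemma}

\begin{proof}
\textit{The divergence.} We have $s = gx/z$ and $st = gy/z$. Moreover,
\begin{gather*}
y \, \partial_y g = -x \, \partial_x g = \eta g, \qquad y \, \partial_y v = -2t^2, \\
x \, \partial_x w = -2(1-\eta) s^2, \qquad y \, \partial_y w = -2\eta s^2, \qquad z \, \partial_z w = 2s^2.
\end{gather*}
So by \eqref{div} and \eqref{radial},
\begin{align*}
\frac{z}{g} \op{div} D = {}& (2-\eta) Q - (1-\eta) s^2 - (2+\eta) \left( Q + \frac{v\varphi}{2} \right) + \eta s^2 \left( 1 - \frac{3v}{4} \right) + t^2 \varphi \\
& + 6vd - 2v \left( f + s^2 \frac{df}{dw} \right) \\
= {}& \left( \frac{1}{4} - 3\eta \right) w + v \left( 6d - 2\varphi - \eta \left( \frac{5}{4} - \frac{9w}{8} \right) - 1.2 \, w + 0.6 \, w^2 \right).
\end{align*}
By Lemma \ref{profile_lemma}(c), $1/4 - 3\eta \geq v/6$ and $\eta \leq 1/12$. Therefore
\begin{equation*}
\frac{z}{g} \op{div} D \geq v \left( 0.106 - \frac{5}{48} + \left( \frac{1}{6} + \frac{3}{32} - 0.24 \right) w \right) > 0.
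\end{equation*}

\textit{The length.} Using $2d + 2h - Q = -5w/4$ and \eqref{Q_identities},
\begin{align*}
2 - |D|^2 &= \frac{w^2(3+w)}{2} + \frac{5}{4} \, s^2 Q v w + v^2 \big( s^2 (2Qh - d^2 - t^2 h^2) - g^2 k^2 \big) \\
&\geq v^2 \left( \frac{3w^2}{2} + s^2 \left( Q \left( \frac{5w}{4} + 2h \right) - d^2 - h^2 \right) - g^2 k^2 \right).
\end{align*}
Here $Q \geq 1$ and $5w/4 + 2h \geq 0.298 + 0.68 \, w$. By \eqref{easy}, $d^2 + h^2 \leq 0.146$ and $g^2 k^2 \leq 0.126$. Hence
\begin{equation*}
2 - |D|^2 \geq v^2 \, (0.026 + 0.528 \, w + 0.82 \, w^2) \geq 0.
\end{equation*}

\textit{The inner product.} Let
\begin{equation*}
J = D_2 + d - h = Q + d - t^2 h, \qquad N = v \, (Q^2 - d^2) + t^2 (Q^2 - 2Qh - h^2).
\end{equation*}
Both are positive by \eqref{easy}, and $D_1 - t^2 D_2 = vJ$. By \eqref{A_plus} and \eqref{D_plus},
\begin{equation} \label{AD}
A \cdot D = s^2 Q \, (u_x D_1 - tg' D_2) - \frac{s^2 vw}{g} \left( (b+\delta) J + \frac{t^2 D_2}{20} \right) - g \, (1 + bw) \, vk.
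\end{equation}
By Lemma \ref{profile_lemma}(e),
\begin{equation*}
u_x D_1 - tg' D_2 = \omega D_1 + \zeta v \, (d - h) + (\zeta - tg') D_2 \geq \omega D_1 + 0.104 \, vJ.
\end{equation*}
By Lemma \ref{profile_lemma}(c), $\delta \leq 1/640$. So by Lemma \ref{profile_lemma}(a)(b) and \eqref{easy},
\begin{equation*}
\frac{b + \delta}{g} \leq \frac{11/60 + 1/640}{1.285} + \frac{1.3}{4} \leq 0.47, \qquad \frac{D_2}{20g} \leq 0.06.
\end{equation*}
We also have
\begin{equation*}
2QD_1 - D_1^2 - t^2 D_2^2 = v \, (Q^2 - vd^2 - 2t^2 Qh - t^2 v h^2) \geq vN.
\end{equation*}
Substituting these bounds into \eqref{AD} and using Lemma \ref{profile_lemma}(d),
\begin{equation} \label{AD2}
\frac{1}{v} \left( A \cdot D - \frac{\omega}{2} \, |D|^2 \right) \geq s^2 G - g \, (1 + bw) \, k - 1.05 \, vk^2,
\end{equation}
where
\begin{equation*}
G = 0.563 \, N + (0.104 - 0.418 \, w) \, J - 0.06 \, t^2 w.
\end{equation*}

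For fixed $w$ the function $G$ is affine in $v$, say $G = vG_1 + t^2 G_0$. We compute
\begin{align*}
G_1 &= (Q + d) \, \big( 0.563 \, (Q - d) + 0.104 - 0.418 \, w \big) \\
&\geq (1.351 + 0.41 \, w - 0.1 \, w^2)(0.469 - 0.086 \, w + 0.056 \, w^2) \\
&\geq 0.633 + 0.076 \, w - 0.007 \, w^2 \geq 0.63 + 0.07 \, w.
\end{align*}
Using $h^2 \leq 0.023$,
\begin{align*}
G_0 \geq {}& 0.563 \, (0.679 + 1.421 \, w + 0.335 \, w^2 - 0.1 \, w^3) \\
& + (0.104 - 0.418 \, w)(1.202 + 0.695 \, w - 0.2 \, w^2) - 0.06 \, w \\
\geq {}& 0.507 + 0.309 \, w - 0.123 \, w^2 + 0.027 \, w^3 \geq 0.5 + 0.2 \, w.
\end{align*}
Together these give
\begin{equation} \label{G_bound}
G \geq 0.5 + 0.2 \, w + 0.13 \, v s^2.
\end{equation}

If $k \leq 0$, then the right-hand side of \eqref{AD2} is nonnegative, because $g \, (1 + bw) \geq 1 \geq 1.05 \, |k|$. Suppose that $k > 0$. The quadratic
\begin{equation*}
0.35 \, s^2 - k = 0.089 - 0.35 \, w + 0.4 \, w^2
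\end{equation*}
has negative discriminant. Thus $k \leq 0.35 \, s^2$, and so
\begin{equation} \label{last1}
1.05 \, vk^2 \leq 0.13 \, vs^4.
\end{equation}
Next, $b \leq 0.606$, so $g \, (1 + bw) \leq 1.36 + 0.83 \, w$. Using $w^3 \geq w^2 - w/4$,
\begin{equation} \label{last2}
\begin{aligned}
s^2 (0.5 + 0.2 \, w) - g \, (1 + bw) \, k &\geq 0.145 - 0.517 \, w + 0.344 \, w^2 + 0.332 \, w^3 \\
&\geq 0.145 - 0.6 \, w + 0.676 \, w^2 > 0,
\end{aligned}
\end{equation}
again because the discriminant is negative. By \eqref{G_bound}, \eqref{last1}, and \eqref{last2}, the right-hand side of \eqref{AD2} is positive.
\end{proof}

\subsection{Checking the matching conditions}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Let $g$ be as in Lemma \ref{profile_lemma}. By \eqref{mse} and \eqref{bc}, the interfaces of \eqref{cells} are minimal and satisfy \eqref{balance}. Define $X_1,X_2,X_3$ on $\Omega_- \cup \Omega_+$ by \eqref{X_defn}. Let $R(P_1,P_2,P_3) = (P_2,P_1,P_3)$, and on $R(\Omega_- \cup \Omega_+)$ set
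\begin{equation*}
X_1(P) = R \, X_2(RP), \qquad X_2(P) = R \, X_1(RP), \qquad X_3 = 0.
\end{equation*}
The isometry $R$ interchanges $E_1$ and $E_2$ and preserves $E_3$.

By Lemmas \ref{A_lemma}, \ref{D_minus_lemma}, and \ref{D_plus_lemma}, the inequalities \eqref{goals} hold. So the $X_i$ are bounded and satisfy Lemma \ref{calib_lemma}(i). By the same lemmas, the pointwise divergences satisfy
\begin{align*}
\op{div} X_1 &> \max\{\op{div} X_2, \op{div} X_3\} && \text{in } \Omega_-, \\
\op{div} X_3 &> \op{div} X_1 > \op{div} X_2 && \text{in } \Omega_+.
\end{align*}
By symmetry, this gives Lemma \ref{calib_lemma}(iii) for the pointwise divergences. The formulas in those lemmas also show that the pointwise divergences are $O(1/|P|)$, hence locally integrable.

On $M_{13}$ we have $s = 1$ and $w = 0$, so \eqref{A_minus} and \eqref{A_plus} both give $X_1 - X_3 = \nu_{13}$. The case of $M_{23}$ is symmetric. On $M_{12}$ we have $t = 1$ and $v = 0$, so \eqref{D_minus} gives $X_1 - X_2 = \sigma \nu_{12}$ from the side $y < x$. The limit from the other side is the same, because $R$ reverses $\nu_{12}$. This proves Lemma \ref{calib_lemma}(ii).

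It remains to show that the distributional divergences equal the pointwise ones. Away from $\{xyz = 0\}$, the fields are smooth up to the boundary of each of the four regions $\Omega_{\pm}$, $R\Omega_{\pm}$. We check that their normal components agree across the hypersurfaces separating these regions.

The field $A$ is continuous across $M_{13}$. On $M_{13}$, both \eqref{D_minus} and \eqref{D_plus} equal
\begin{equation*}
\big( 1, \ -t(1 + v/2), \ -0.09 \, gv \big)
\end{equation*}
plus a multiple of $P$, and $P$ is tangent to the cone $M_{13}$. So the normal components of $X_1$ and $X_2$ agree across $M_{13}$, and by symmetry across $M_{23}$.

Now consider the hypersurface $\{x = y\}$, with unit normal $\nu = (1,-1,0)/\sqrt{2}$. By the definition of the reflected fields, we need the limits from the side $y < x$ to satisfy $(X_1 + X_2) \cdot \nu = 0$. Here $v = 0$, $Y = 0$, and $P \cdot \nu = 0$, while $\nabla u \cdot \nu = \sigma W/2$ by \eqref{bc}. Hence
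\begin{equation*}
\frac{A \cdot \nu}{W} = \frac{\sigma \alpha}{2}, \qquad \frac{D \cdot \nu}{\sqrt{2}} = \alpha,
\end{equation*}
where $\alpha = 1$ on the boundary of $\Omega_-$ and $\alpha = sQ$ on the boundary of $\Omega_+$. By \eqref{X_defn}, $(X_1 + X_2) \cdot \nu = 0$.

Thus the distributional and pointwise divergences agree on $\{xyz \neq 0\}$. The set $\{xyz = 0\}$ is a union of three subspaces of codimension at least two. It can therefore be removed using cutoff functions whose gradients tend to zero in $L^1_{\rm loc}$. Since the $X_i$ are bounded, the two divergences agree on all of $\mathbb{R}^7$. All the hypotheses of Lemma \ref{calib_lemma} now hold.
\end{proof}

\end{document}
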